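\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Div}{{\rm Div}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\pt}{\pi_1^{\rm t}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\fM}{{\mathfrak M}}
\newcommand{\fN}{{\mathfrak N}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bX}{\bar X}

\begin{document}

\title[Stratified bundles and tame fundamental group]{Regular singular stratified bundles and tame fundamental group}
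\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth quasi-projective variety over an algebraically closed field of characteristic $p>0$. We prove that the irreducible regular singular stratified bundles on $X$ all have rank $1$ exactly when the tame fundamental group has a pro-$p$ commutator subgroup. We also prove that all regular singular stratified bundles are sums of rank $1$ objects exactly when this group is abelian of order prime to $p$. No good compactification is assumed, and the exponents are arbitrary. For projective $X$ this is the theorem of Esnault and Sun.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. On a smooth connected $k$-variety $X$, stratified bundles take the place of complex local systems. For projective $X$, Gieseker \cite[p.~8]{Gi} conjectured three equivalences between properties of these bundles and properties of the \'etale fundamental group. Esnault and Mehta \cite{EM} proved the first, and Esnault and Sun \cite[Theorem~3.9]{ES} proved the other two.

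The purpose of this article is to remove properness from the theorem of Esnault and Sun. On an open variety one considers regular singular bundles, and the group which matches them is the tame fundamental group $\pt$. For every smooth connected quasi-projective $X$ we show the following (see Theorem~\ref{main}).
\begin{itemize}
\item[(i)] All regular singular stratified bundles are trivial if and only if $\pt=1$.
\item[(ii)] All irreducible regular singular stratified bundles have rank $1$ if and only if $[\pt,\pt]$ is a pro-$p$-group.
\item[(iii)] All regular singular stratified bundles are direct sums of rank $1$ objects if and only if $\pt$ is abelian of order prime to $p$.
\end{itemize}
The substance is in (ii) and (iii). Statement (i) follows quickly from (iii) and is included for completeness.

Earlier extensions concern mostly the first equivalence. Langer and Zhang \cite{LZ} prove it for normal proper varieties. Esnault and Srinivas \cite{ESr} prove it over $\bar\F_p$ when $X$ has a normal projective compactification with boundary of codimension at least $2$. Relative versions for smooth projective varieties are in \cite{SZ}. In the regular singular setting, (i) is \cite[Question~3.1~ii)]{Es}, and Kindler \cite{Ki2} proved it for bundles with abelian monodromy when $X$ has a good compactification. Gieseker \cite[Theorem~5.3]{Gi} obtained the splitting in (iii) on complements of strict normal crossings divisors in projective space.

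As in \cite{EM} and \cite{ES}, we obtain coverings from Frobenius periodic bundles, which are found with Hrushovski's theorem. Two new difficulties appear. First, on a compactification Frobenius acts through several maps, applied in an order dictated by the $p$-adic digits of the exponents. Second, when the digits have long gaps, an irreducible bundle can look reducible for arbitrarily many consecutive steps. We show that along such gaps the orbits become generic in a uniform way. This allows us to permute pieces of orbits and to close them up into a cycle.

Section~2 reduces the problem to surfaces. Section~3 shows that, when $[\pt,\pt]$ is a pro-$p$-group, characters with non-zero $H^1$ have bounded ramification, and that in the Picard variety they are confined to the supersingular part. Section~4 reduces the key statement, Theorem~\ref{key}, to a finiteness theorem on Frobenius orbits, which is proved in Section~5. Section~6 contains the main theorem.

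\section{Regular singular stratified bundles}

A stratified bundle on $X$ is an $\sO_X$-coherent $\sD_X$-module $E$. Equivalently, it is a sequence of bundles $E=E_0,E_1,\dots$ with isomorphisms $F^*E_{n+1}\cong E_n$, where $F$ is the absolute Frobenius \cite[Theorem~1.3]{Gi}. Here $E_n\subset E$ is the sheaf of sections which are horizontal for the operators of order $<p^n$.

A good partial compactification is an open immersion $X\subset\bX$ with $\bX$ smooth and $D=\bX\setminus X$ a strict normal crossings divisor. It is a good compactification if $\bX$ is projective. The bundle $E$ is \emph{regular singular} if it extends to a torsion free $\sO$-coherent $\sD_{\bX}(\log D)$-module $\bar E$ on every good partial compactification.

An \'etale covering is \emph{tame} if it is tamely ramified at every divisorial valuation. Tameness is stable under pullback, and it can be checked on a good compactification when there is one \cite{KS}. We use the following facts.

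\begin{thm}[Gieseker, Kindler]\label{facts}\
\begin{itemize}
\item[(1)] Regular singularity is preserved by pullback along morphisms of smooth varieties \cite[Theorem~1.3]{Ki3}.
\item[(2)] The stratified bundles trivialized by tame coverings are the regular singular ones with finite monodromy. They form the category of continuous $k$-representations of $\pt(X)$ \cite[Theorem~1.1, Corollary~1.2]{Ki1}.
\item[(3)] One can choose $\bar E$ locally free. It has finitely many exponents in $\Z_p$ along each component of $D$. If they are all integers, then $E$ extends to a stratified bundle on $\bX$ \cite[\S3]{Gi}, \cite[\S5]{Ki1}.
\end{itemize}
\end{thm}

When $X$ has a good compactification, part (1) of the next proposition is contained in the Lefschetz theorem of Esnault and Kindler \cite{EK}, whose method we adapt.

\begin{prop}\label{lef}
Let $X$ be smooth, connected and quasi-projective of dimension $n\ge3$. There are an algebraically closed field $K\supset k$, a smooth connected curve $C\subset X$, and a smooth connected surface $X'$ with $C_K\subset X'\subset X_K$, such that:
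\begin{itemize}
\item[(1)] $\pt(X')\to\pt(X)$ is injective;
\item[(2)] if $E$ is regular singular on $X$, then so is $E|_{X'}$, and every rank $1$ subobject of $E|_C$ extends to a subobject of $E$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: finitely many valuations detect tameness.}
By \cite[Theorem~7.3]{dJ} there is an alteration $Y\to X$ with a good compactification $\bar Y$, and a finite group $G$ acting on $(\bar Y,Y)$, such that $k(Y)^G$ is purely inseparable over $k(X)$.

Extend each divisorial valuation $v$ of $k(X)$ to $k(Y)$. Let $Q\subset G$ be its wild inertia group. Intersect $\bar Y^Q$ with the open strata defined by the boundary, and let $Z$ be the connected piece which contains the center of $v$. There are finitely many pairs $(Q,Z)$. Choose one valuation for each pair, and add the restrictions to $k(X)$ of the boundary divisors of $\bar Y$.

Suppose a Galois covering of $X$ is tame at the chosen valuations. Its compositum $Y'$ with $Y$ is tame over $Y$ and Galois over $k(Y)^G$. Let $Q_1,Q_2$ be the wild inertia groups on $Y'$ of two valuations with the same pair $(Q,Z)$. They map isomorphically onto $Q$. By Abhyankar's lemma, the reduced preimage of $Z$ in the normalization $\bar Y'$ is \'etale over $Z$. So $Q_1$ fixes pointwise a connected component of this preimage, and that component maps onto $Z$.

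After a conjugation, $Q_1$ and $Q_2$ therefore fix the same geometric point. Both are Sylow $p$-subgroups of the preimage of $Q$ in its stabilizer, so they are conjugate. Hence the covering is tame at every $v$.

We now fix a normal projective compactification $\bX$, with boundary a divisor $D$, on which the chosen valuations with center outside $X$ are components of $D$. A covering of $X$ which is tame along these components is tame.

\emph{Step 2: the surface.}
Take a general linear projection $f:\bX\to\PP^n$ and a general line, with preimage $\bar C$. Put $C=\bar C\cap X$. Let $T$ be the space of planes containing the line, and put $\bX_t=f^{-1}(t)$. For general $t$, the surface $\bX_t$ is normal and $\bX_t\cap X$ is smooth. Call a point of $\bX_t$ good if $\bX$, $D$ and $\bX_t$ are smooth there and $\bX_t$ is transversal to $D$. All but finitely many points are good, including those of $\bar C$.

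Let $X'$ be the geometric generic member of the family $\bX_t\cap X$. Spread out a good compactification of $X'$ over a smooth $k$-variety. By pullback to the total space, tame coverings of $X$ and regular singular bundles on $X$ restrict to objects of the same kind on $X'$.

A tame covering of $X'$ spreads out over some $T'$ \'etale over $T$. Let $\mathcal Y$ be the normalization in this covering of the total space of the $\bX_t$ over $T'$. Its generic fiber is a normal surface, so after shrinking $T'$ we may assume that $\mathcal Y$ is Cohen--Macaulay.

Fix a general closed point $t$ of $T'$, and let $\mathfrak X$ be the formal completion of $\bX$ along $\bX_t$. Away from $\bar C$ the total space is \'etale over $\bX$, so $\mathcal Y$ defines a finite covering of $\mathfrak X\setminus\bar C$. At good points $\mathcal Y_t\to\bX_t$ is \'etale or Kummer, so there it extends uniquely to a covering of $\mathfrak X$ of the same kind. The two coverings glue to a Cohen--Macaulay formal algebra. Its direct image under $f$ is locally free.

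The pair $(\PP^n,\PP^2)$ satisfies the effective Lefschetz condition \cite[IV, Theorem~1.5]{Ha}. So this algebra comes from a finite covering of a neighborhood of $\bX_t$ in $\bX$. Every prime divisor of $\bX$ passes through a good point. By purity and Step~1 we obtain a tame covering of $X$. Its pullback agrees with $\mathcal Y$ formally along the proper fiber over $t$. It therefore agrees with $\mathcal Y$ over $\hat\sO_{T',t}$, and hence on $X'$. This proves (1).

\emph{Step 3: subobjects.}
Let $\bar L\subset\bar E|_{\bar C}$ be the saturation of a rank $1$ subobject. Locally choose coordinates $y_1,\dots,y_n$ with $\bar C=\{y_2=\dots=y_n=0\}$ and $D\subset\{y_1=0\}$. The operators in $y_2,\dots,y_n$ identify the completion of $\bar E$ along $\bar C$ with $\bar E|_{\bar C}[[y_2,\dots,y_n]]$. Thus $\bar L$ extends uniquely to a formal line subbundle stable under $\sD(\log D)$.

Formal rational functions on $\bX$ along $\bar C$ are rational \cite[Theorems~2.7 and~3.3]{HM}. So this subbundle comes from a line in the generic fiber of $E$ which is stable under all differential operators. Its saturation is the required subobject.
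\end{proof}

From here to the end of Section~5, $X$ is a surface with a good compactification $\bX$ and boundary $D=\bigcup_aD_a$. We assume
\begin{itemize}
\item[(C)] $[\pt(X),\pt(X)]$ is a pro-$p$-group.
\end{itemize}
This condition passes to closed subgroups and to quotients. In particular, no tame covering of $X$ dominates a hyperbolic curve, since the tame fundamental group of such a curve is non-abelian at primes $\ell\ne p$, and so are its open subgroups.

\begin{lem}\label{rankone}
Let $Y\to X$ be a connected tame covering. Every rank $1$ stratified bundle on $Y$ is the product of a pullback from $X$ and an object of finite order. If $\pt(X)=1$, then every rank $1$ stratified bundle on $X$ is trivial.
\end{lem}

\begin{proof}
An element of the group $\Pi(X)$ of rank $1$ objects is given by $L_n\in\Pic(\bX)$ and divisors $d_n\in\Div_D$ supported on $D$, with $pL_{n+1}=L_n+[d_n]$. For $z_n\in\Div_D$, the data $(L_n+[z_n],\,d_n+pz_{n+1}-z_n)$ give the same element. Let $\Pi^0(X)$ be the subgroup given by data with all $L_n$ and $d_n$ algebraically trivial. The classes of the $L_n$ in ${\rm NS}(\bX)/\Div_D$ are infinitely $p$-divisible, hence torsion. So $\Pi(X)/\Pi^0(X)$ is torsion.

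The group $\Pi^0(X)$ is divisible. To divide by $p$, shift the sequence. For a prime $\ell\ne p$, choose algebraically trivial $z_n$ recursively so that all $d_n$ become divisible by $\ell$ in $\Div^0_D$. Then use that $\Pic^0(\bX)$ and $\varprojlim_p\Pic^0(\bX)$ are divisible.

By Kummer theory, ${\rm Hom}(\pt(X),\Q_\ell)$ has dimension $2\dim\Pic^0+{\rm rk}\,\Div_D^0$. By (C), this number is the same for $X$ and $Y$. So pullback is an isogeny on the complexes $[\Div^0_D\to\Pic^0]$, and $\Pi^0(X)\to\Pi(Y)$ has torsion cokernel. Divisibility now gives the first assertion.

Since $F^*$ is an autoequivalence, an object of finite order has order prime to $p$. It is therefore trivialized by a tame Kummer covering. If $\pt(X)=1$, then $\Pi^0(X)=0$, and the second assertion follows.
\end{proof}

\section{Extensions of characters}

Characters are continuous, with values in $\bar\F_p^\times$.

\begin{prop}\label{unram}
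There is a tame Galois covering $Y\to X$ such that every character $\chi$ of $\pt(Y)$ with $H^1(\pt(Y),\chi)\ne0$ is unramified on a good compactification of $Y$.
\end{prop}

\begin{proof}
Let $\chi$ be a ramified character of $\pt(X)$ with $H^1(\pt(X),\chi)\neq0$, and let $R\subset D$ be its ramification divisor. We claim that $R$ is negative definite. If not, by Perron--Frobenius a connected component $R_0$ of $R$ is the support of a nef effective divisor.

A non-zero class defines an action of $\pt(X)$ on the affine line without fixed point. Its image $G$ is finite. The translations in $G$ form a non-zero group stable under the values of $\chi$, so there are at least $3$ of them.

Consider the normalization of $\bX$ in the $G$-covering. The stabilizer of a point over $R_0$ is non-trivial of order prime to $p$, so it has a unique fixed point on the line. This fixed point is constant along each curve over $R_0$, and it depends equivariantly on the point. Hence the preimage of $R_0$ has at least $3$ connected components. On a resolution $\tilde X$ we obtain three disjoint, non-zero, nef effective divisors $R_1,R_2,R_3$ in the boundary. By the Hodge index theorem they are numerically proportional, of square zero.

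Such divisors are fibers of a morphism to a curve (compare \cite{To}, \cite{BPS}). Indeed, let $B$ be the largest abelian subvariety of $\Pic^0(\tilde X)$ which is trivial on the normalized components of $R_3$. If $B=0$, then suitable multiples of $R_1$ and $R_2$ are linearly equivalent. If $B\ne0$, the non-constant map $\tilde X\to B^\vee$ contracts $R_3$, so its image is a curve by the index theorem. In both cases the $G$-covering of $X$ dominates a curve with three points removed, contradicting (C).

The ramification of $\chi$ is given by numbers $w_a\in\Q/\Z$ such that $\sum_{D_a\subset R}w_aD_a$ is numerically equivalent to an integral divisor. Since $R$ is negative definite, their denominators are bounded. So there are finitely many characters $\chi_i$ such that each $\chi$ with $H^1\ne0$ has some $\chi\chi_i^{-1}$ unramified.

Let $Y$ be the covering defined by the $\chi_i$. By (C), every character of $\pt(Y)$ extends to $\pt(X)$, and the induced representation is the sum of its extensions. Shapiro's lemma concludes the proof.
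\end{proof}

\begin{thm}[Hrushovski {\cite[Corollary~1.2]{Hr}}, see also \cite{Va}]\label{hru}
Let $V$ be a geometrically irreducible variety over $\F_q$. Let $\Gamma$ be an irreducible $\bar\F_q$-variety with two dominant morphisms to $V_{\bar\F_q}$. Then some point of $\Gamma$ maps to a pair $(v,{\rm Frob}_q^m(v))$.
\end{thm}

\begin{lem}\label{periodic}
Let $g$ be an endomorphism of a quasi-separated algebraic stack locally of finite type over $\F_p$. Let $\xi$ be a point of its topological space with $g(\xi)=\xi$. Then every constructible set $B$ containing $\xi$ contains the whole orbit of a $g$-periodic $\bar\F_p$-point.
\end{lem}

\begin{proof}
Choose an irreducible $\F_p$-variety $V$ mapping into $B$, with generic point over $\xi$. The constructible set $\{(v,v'):g(v)\cong v'\}$ contains a point lying over the generic point in both factors. So it contains an irreducible $\bar\F_p$-variety which dominates a geometric component of each factor. After composing the second projection with a power of Frobenius, the two components coincide.

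Theorem~\ref{hru} gives $v$ such that $g(v)$ is isomorphic to a Galois conjugate of $v$. Since $g$ commutes with the Galois action, $v$ is periodic and its orbit lies in $B$.
\end{proof}

We write $\Pic^\tau$ for the reduced group of numerically trivial line bundles on $\bX$. In the next proof, the count of torsion points is modeled on Raynaud \cite{Ra} and Tamagawa \cite{Ta}.

\begin{prop}\label{ss}
There are an integer $c$ and a closed subgroup $A\subset\Pic^\tau$, whose identity component is supersingular or zero, such that $F^{c*}=0$ on $H^1(\bX,\alpha)$ for all $\alpha\in\Pic^\tau\setminus A$.
\end{prop}

\begin{proof}
The closures of the constructible sets $\{\alpha:F^{n*}\ne0\text{ on }H^1(\alpha)\}$ decrease with $n$. For $n\ge c$ they equal a fixed closed set $J$, and $pJ\subset J$. For large $e$, multiplication by $p$ permutes the components of $p^eJ$. Let $C$ be one of them, with $qC=C$ and $q=p^b$.

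Suppose that $C$ has finite stabilizer. The theorem of Pink and Roessler \cite[Theorem~3.1]{PR}, applied to multiplication by $q$, says that $C$ lies in a translate of a supersingular abelian subvariety. Hence $(q-1)C$ lies in the maximal supersingular abelian subvariety $A_{\rm ss}$. If this holds for all $C$, we can take $A=\{\alpha:m\alpha\in A_{\rm ss}\}$ for a suitable $m$. It remains to exclude that $C$ is stable under an abelian subvariety $B$ of dimension $g>0$.

No power of $F^*$ vanishes on $H^1$ at the generic point of $C$. Spread out over an $\F_p$-variety. There are an integer $n$ and a dense open set $O$ of the model of $C$ on which $F^{bn*}$ and $F^{b(n+1)*}$ have the same positive rank. If $q^j\alpha\in O$ for all $j$, then no power of $F^*$ vanishes on $H^1(\alpha)$.

By Lemma~\ref{periodic}, on some geometric closed fiber $\bX_s$ there is an $\alpha_0$ with $q^N\alpha_0=\alpha_0$ whose orbit lies in $O$. The group $\pi_1(\bX_s)$ is a quotient of $\pt(X)$, so it satisfies (C).

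Put $m=q^{Ni}-1$, with $i\to\infty$. A fixed divisor of $B_s$ contains $O(m^{2g-2})$ points of $B_s[m]$, as one sees by intersecting it with the preimage under $[m]$ of a general curve through $0$. The $q$-orbits of the points of $\alpha_0+B_s[m]$ have length at most $Ni$. So $(1-o(1))m^{2g}$ of these points have their orbit in $O$.

Let $X_1$ be the \'etale covering of $\bX_s$ defined by $\alpha_0$, and $X_m$ the one defined by $\alpha_0$ and $B_s[m]$. Artin--Schreier theory gives
\begin{equation}\label{lower}
\dim H^1(X_m,\F_p)\ge(1-o(1))m^{2g}.
\end{equation}
The covering $X_m$ is a component of the pullback of $[m]$ along the non-constant map $f_1:X_1\to B_s^\vee$. Let $f_m:X_m\to B_s^\vee$ be the projection.

Suppose $f_1$ is generically finite. The pullback $Z$ under $f_m$ of a general hyperplane section is irreducible, nef and big. Its preimage in every connected \'etale covering is connected. Hence $\dim H^1(X_m,\F_p)\le p_a(Z_{\rm red})$. Both $Z^2$ and $K_{X_m}\cdot Z$ are $O(m^{2g-2})$, which contradicts \eqref{lower}.

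Suppose the image of $f_1$ is a curve. By (C), the Stein factorization of every connected \'etale covering of $X_1$ over this curve has genus $1$. So a $\Z/p$-covering of $X_m$ which splits on the geometric generic fiber comes from an \'etale covering of an elliptic curve. The generic fiber does not depend on $m$. Hence $\dim H^1(X_m,\F_p)$ is bounded, again contradicting \eqref{lower}.
\end{proof}

\section{Parabolic bundles}

In this section and the next we prove the following theorem.

\begin{thm}\label{key}
Assume {\rm(C)}, and assume that every character $\chi$ with $H^1(\pt(X),\chi)\ne0$ is unramified on $\bX$. Let $E$ be an indecomposable regular singular stratified bundle on $X$. Then $E$ has a subobject of rank $1$, and its exponents along each $D_a$ are congruent to one another modulo $\Z$.
\end{thm}

Let $r$ be the rank of $E$, and fix an ample divisor $H$ on $\bX$. Let $A$ be as in Proposition~\ref{ss}. Choose a homomorphism $\psi:\Pic^\tau\to A_0\otimes k$ whose restriction to $A$ has finite kernel, where $A_0$ is an abelian variety over $\F_{p^2}$ whose Frobenius is multiplication by $p$.

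All these data, apart from $E$, are defined over a finitely generated field $k_0$. Its field of constants is $\F_q$ with $q=p^{2a_0}$. We spread them out over a smooth $\F_q$-variety $S$ with function field $k_0$, which we shrink when needed. In particular, Proposition~\ref{ss} holds on all geometric fibers.

\subsection*{States}
A \emph{parabolic bundle} is a bundle $V$ on $X$ with real valuations $v_a$ on its generic fiber, satisfying the following condition. Near each point of $\bX$, the bundle $V$ has a basis $(e_j)$ such that, for the $D_a$ through that point,
$$v_a\Big(\sum f_je_j\Big)=\min_j\big({\rm ord}_{D_a}f_j+v_a(e_j)\big).$$
The numbers $v_a(e_j)$ are the weights. In rank $1$, these objects are the $L(\sum w_aD_a)$ with $w_a\in\R$. For rational weights they are vector bundles on a root stack \cite{Bo}. We use the parabolic Chern character \cite{IS}. Frobenius pullback multiplies weights and $c_1$ by $p$, and $\ch_2$ by $p^2$.

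If one retains only the generic fiber with its valuations at all prime divisors, subspaces and quotients inherit the structure. The $H$-semistable objects of degree $0$ then form an abelian category of finite length.

\begin{defn}
A parabolic bundle over an algebraically closed field is \emph{standard} if it is a direct sum of \emph{blocks} $\Lambda_\chi\otimes U_\chi$. Here $\Lambda_\chi$ is a parabolic line bundle with numerically trivial $c_1$, and $U_\chi$ is a successive extension of numerically trivial line bundles on $\bX$.
\end{defn}

If we group the blocks according to their weights modulo $\Z$, the decomposition is unique, because different blocks then have no common Jordan--H\"older factor.

Let $I_a\subset\Z_p$ be the set of negatives of the exponents of $\bar E$ along $D_a$, and put $I=\coprod I_a$. In $\R^I$ consider the hyperplanes $\ell(w)=m$, where $m\in\Z$ and $\ell\neq0$ is an integral linear form with coefficients of absolute value at most $M$. We choose $M$, in terms of $\bX,D,H,r$, so large that all the forms met below are included.

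The hyperplanes cut $\R^I$ into relatively open \emph{faces}. A \emph{chamber} is the closure of a face of maximal dimension contained in $[0,1]^I$. Every map
\begin{equation}\label{kappa}
\kappa(w)=p^{-N}(w+n),\qquad N\ge0,\quad n\in\Z^I,
\end{equation}
sends each face into a single face.

\begin{defn}
A \emph{state} $P$ on a chamber $\Delta$ is a rank $r$ bundle $V$ on $X$ with an atlas of the following kind. A chart consists of an open set $U\subset\bX$, a basis of $V$ on $U\setminus D$, and a label $i_a(e)\in I_a$ for each basis vector $e$ and each $D_a$ meeting $U$. On overlaps, the coefficient of $e'$ in $e$ has order along $D_a$ at least $w_{i_a(e)}-w_{i_a(e')}$ for all $w\in\Delta$.

For $w\in\Delta$, we write $P(w)$ for the parabolic bundle with $v_a(e)=w_{i_a(e)}$.
\end{defn}

The definition makes sense in families. A state is determined by $P(w)$ for one interior point $w$, which we may take rational with denominators prime to $p$. So the states on all chambers form an algebraic stack $\fS$, locally of finite type over $k_0$, with a model $\fS_S$.

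For $i\in I_a$, the basis vectors with label $i$ define a graded piece $\gr_iP(w)$, which is a parabolic bundle on the curve $D_a$. Put
$$\varphi_i(P,w)=\deg\gr_iP(w)+{\rm rk}(\gr_i)\,w_i\,D_a^2.$$
This is locally constant in families. As a function of $w$, it is an integer plus an integral linear form with bounded coefficients. The degree in $P(w)$ of a subspace of the generic fiber has the same shape.

A \emph{word} $u$ of length $N$ from $\Delta$ to $\Delta'$ is a map $\kappa_u$ as in \eqref{kappa} such that $\Delta_u:=\kappa_u(\Delta')\subset\Delta$. It defines a morphism from states on $\Delta$ to states on $\Delta'$ by
$$(uP)(w)=F^{N*}\big(P(\kappa_uw)\big).$$
The new bases are $\prod_at_a^{-n_{i_a(e)}}F^{N*}e$, where $t_a$ is a local equation of $D_a$. One has $\varphi_i(uP,w)=p^N\varphi_i(P,\kappa_uw)$. We compose words as morphisms. There are finitely many words of each length, and every word is uniquely a composite of words of length $1$.

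Fix $C_0>0$. Let $\fM\subset\fS$ be the open substack of states for which, at some $w\in\Delta$, the numbers
$$|c_1\cdot H|,\quad|c_1\cdot K_{\bX}|,\quad|\ch_2|,\quad|\varphi_i|,\quad\mu_{\max}$$
are all less than $C_0$. The scaling rules give
\begin{equation}\label{back}
uP\in\fM\ \Longrightarrow\ P\in\fM.
\end{equation}
The stack $\fM$ is of finite type, also over $S$. Indeed, a state is the bundle $G$ on $\bX$ spanned by the bases, together with filtrations of the $G|_{D_a}$. The inequalities bound the degrees of the graded pieces, then the Hilbert polynomial of $G$, and also $\mu_{\max}(G)$. Boundedness follows from \cite[Theorem~4.2]{La}.

\begin{lem}\label{chain}
For large $n$ there are states $P_n$ with underlying bundle $E_n$, on chambers $\Delta_n$, and words of length $1$ taking $P_{n+1}$ to $P_n$. The chamber $\Delta_n$ contains the point
$$w^n=\big(p^{-n}(i\bmod p^n)\big)_{i\in I}\in[0,1)^I,$$
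and the affine maps of these words send $w^n$ to $w^{n+1}$. If $C_0$ is large, all $P_n$ lie in $\fM$.
\end{lem}

\begin{proof}
Near a point of $\bX$, choose coordinates $t_1,t_2$, each of which is a unit or an equation of some $D_a$. The operators $t_j^m\partial_j^{(m)}$ with $m<p^n$ generate the algebra of functions on $(\Z/p^n)^2$. So $\bar E$ has a local basis of eigenvectors $e$, with eigenvalues $-b$, where $b\in\{0,\dots,p^n-1\}^2$. The sections $t^be$ form a basis of $E_n$ off $D$.

The entry of $b$ corresponding to $D_a$ is the residue of an element of $I_a$, which is unique for $n\ge n_0$. We take that element as the label. The valuation $p^{-n}{\rm ord}_{D_a}$, computed in $\bar E$, makes $E_n$ a parabolic bundle with weights $w^n$. The weights of distinct labels in $I_a$ are distinct modulo $\Z$. So this atlas is a state on any chamber containing $w^n$.

Write $w^{n+1}=(w^n+d_n)/p$, where $d_n$ is the vector of $n$-th digits. Choose $\Delta_{n_0}\ni w^{n_0}$, and let $\Delta_{n+1}$ be the chamber containing $(\Delta_n+d_n)/p$. Eigenvectors at level $n+1$ are eigenvectors at level $n$, so this word takes $P_{n+1}$ to $P_n$. Finally choose $C_0$ with $P_{n_0}\in\fM$, and use \eqref{back}.
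\end{proof}

\subsection*{Standard weights}
For a geometric point $P$ of $\fS_S$, put
$$\Sigma(P)=\{w\in\Delta:\ P(w)\text{ is standard and all }\varphi_i(P,w)=0\}.$$
If $\Sigma(P)\ne\emptyset$, then $P\in\fM_S$. We call a word $u$ \emph{standard at $P$} if $\Delta_u\cap\Sigma(P)\ne\emptyset$.

\begin{lem}\label{sigma}\
\begin{itemize}
\item[(1)] If $w\in\Sigma(P)$, then the closure of the face of $w$ lies in $\Sigma(P)$, with the same decomposition and flags of $V$.
\item[(2)] The function $P\mapsto\Sigma(P)$ is constructible on $\fM_S$.
\item[(3)] Suppose that $P$ specializes to $P^0$ in $\fM$, that $w\in\Sigma(P)$, and that $P^0(w)$ is semistable. Then $w\in\Sigma(P^0)$.
\item[(4)] If $P\in\fM_S(\bar\F_p)$ and $uP\cong P$ for a word $u$ of positive length, then $u$ is standard at $P$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Let $w'$ lie in the closure of the face. The map $w_i+m\mapsto w'_i+m$, for $i\in I_a$ and $m\in\Z$, is well defined and weakly increasing. It transforms the valuation $v_a$ of $P(w)$ into that of $P(w')$. So the decomposition persists, and a block with weights $w_{i_a}$ is twisted by $\sum_a(w'-w)_{i_a}D_a$.

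For $\gamma$ in a fixed set of generators of ${\rm NS}(\bX)$, the form $\sum_aw_{i_a}D_a\cdot\gamma$ is an integer at $w$, hence constant on the face. So the twist is numerically trivial. Likewise the $\varphi_i$ remain zero.

(2) By (1) it suffices to test one rational point in each face. The standard bundles with given rational weights are parametrized by a scheme of finite type. So Chevalley's theorem applies.

(3) Realize the specialization over a discrete valuation ring, with the blocks and flags defined over its fraction field. Group the blocks by weights. Let $V'$ be a step in the flag of a block, and let $s$ be a generator of $\det V'$ with non-zero reduction $s^0$. The valuations of $s$ define a real divisor ${\rm div}(s)$ which represents $c_1(V')$.

Writing $s$ in the charts shows that ${\rm div}(s^0)$ minus the specialization of ${\rm div}(s)$ is effective. Its degree is at most $0$ by semistability, so it vanishes. Hence the limit of each block has a flag whose graded pieces are numerically trivial, with unchanged weights.

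These limits are subobjects of degree $0$ without common Jordan--H\"older factors. So $P^0(w)$ is their direct sum, first in codimension $1$ and then everywhere. Each summand is $\Lambda\otimes U$, where $U$ is filtered by numerically trivial line bundles tensored with ideals of finite subschemes. These subschemes are empty because $\ch_2(P^0(w))=\ch_2(P(w))=0$.

(4) The fixed point $w\in\Delta_u$ of $\kappa_u$ has denominators prime to $p$, and $F^{N*}P(w)\cong P(w)$. In particular $\varphi_i(P,w)=0$. By \cite[Satz~1.4]{LS}, applied on the root stack, $P(w)$ comes from an $\bar\F_p$-representation of $\pt(X_s)$.

The specialization map $\pt(X)\to\pt(X_s)$ is surjective and maps inertia groups onto inertia groups \cite[XIII]{SGA1}. By (C), the composition factors of the representation are characters \cite[Lemma~2.5]{ES}. By the second assumption of Theorem~\ref{key}, there are no non-trivial extensions between characters with different ramification.

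So the representation is $\bigoplus\chi\otimes\rho_\chi$, with inertia acting unipotently on each $\rho_\chi$. Tame inertia has order prime to $p$, so $\rho_\chi$ is unramified. Thus $P(w)$ is standard.
\end{proof}

\begin{lem}\label{closure}
There is an integer $c_*\ge1$ with the following property. Suppose that $P$ specializes to $P^0$, that $v$ has length $c_*$, and that $vuP^0\in\fM$. If $vu$ is standard at $P$, then $u$ is standard at $P^0$.
\end{lem}

\begin{proof}
Let $w\in\Delta_{vu}\cap\Sigma(P)$, and put $z=\kappa_u^{-1}w$. Since $vuP^0\in\fM$, every subspace of $(uP^0)(z)$ has degree at most $C_1p^{-c_*}$, where $C_1$ depends only on $\fM$.

Write $z$ as a convex combination of at most $|I|+1$ vertices of its face. Let $z'$ be a vertex with coefficient at least $1/(|I|+1)$. The degree of a subspace is an affine function of constant sign on this face. So its value at $z'$ is at most $(|I|+1)C_1p^{-c_*}$. Values at vertices have bounded denominators. Hence, for $c_*$ large, this value is at most $0$.

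Thus $(uP^0)(z')$ is semistable of degree $0$, and so is $P^0(\kappa_uz')$. The point $\kappa_uz'$ lies in the closure of the face of $w$. We conclude by Lemma~\ref{sigma}~(1) and~(3).
\end{proof}

\begin{thm}\label{finite}
There is an integer $m_0$ with the following property. Let $u_1,\dots,u_m$ be words of positive length with $u_m\cdots u_1P\in\fM$. If no $u_j$ is standard at $u_{j-1}\cdots u_1P$, then $m\le m_0$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{key}, assuming Theorem~\ref{finite}]
By Theorem~\ref{finite} there is an $n$ such that, for every $m>n$, the word from $P_m$ to $P_n$ is standard at $P_m$.

For each $m$, the generic fiber of $E_n$ then contains a line which is a pullback under $F^{m-n}$, and whose degree in the bundle $G$ of $P_n$ is bounded below independently of $m$. The saturated line subsheaves of $G$ with degree bounded below form a scheme of finite type. In it, stability under the operators of order $<p^{m-n}$ defines a decreasing sequence of non-empty closed subsets. So some line is stable under all operators. Its pullback under $F^n$ gives a rank $1$ subobject of $E$.

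Now fix $n'\ge n$. For each $m>n'$ we obtain a point $z\in\Sigma(P_{n'})$ with $\|z-w^{n'}\|_\infty\le p^{n-n'}$, such that the blocks of $P_{n'}(z)$, grouped by weights, are pullbacks under $F^{m-n'}$. This decomposition depends only on the face of $z$, and some face occurs for infinitely many $m$. The corresponding decomposition is then stable under all differential operators. Since $E$ is indecomposable, it has a single block.

Thus $z_i-z_j\in\Z$ for $i,j\in I_a$. It follows that $i-j\in\Z_p$ is congruent modulo $p^{n'}$ to an integer of absolute value at most $2p^n$. This holds for all $n'$, so $i-j\in\Z$.
\end{proof}

\section{Frobenius orbits}

We now prove Theorem~\ref{finite}. Points and closures refer to the topological spaces of stacks over $k_0$. Let $K_0\supset k_0$ be an infinite finitely generated field, to be chosen later. A point has \emph{degree at most $d$} if it has a representative over an extension of $K_0$ of degree at most $d$. Morphisms preserve this property.

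\begin{defn}
Let $Y$ and $W$ be irreducible closed subsets of stacks of finite type. A sequence $(\nu_n)$ of finitely supported probability measures on morphisms \emph{spreads $Y$ over $W$} if the following holds. For every $d$, every $\epsilon>0$ and every non-empty open $O\subset W$, there are a non-empty open $O'\subset Y$ and an integer $n_0$ such that
$$\nu_n\{u:u(y)\in O\}\ge1-\epsilon$$
for all $n\ge n_0$ and all $y\in O'$ of degree at most $d$.
\end{defn}

Such sequences can be composed, by choosing the morphisms independently. A single morphism which sends the generic point of $Y$ to that of $W$ spreads $Y$ over $W$.

The next lemma is a uniform version of the density theorem for return times in Noetherian spaces \cite{BGT}.

\begin{lem}\label{cyclic}
Let $g$ be an endomorphism of a stack of finite type. Assume that every positive power $h$ of $g$ satisfies the following condition.
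\begin{itemize}
\item[$(*)$] For every $d$ and every closed $T$ with $hT\subset T$, there is an $n_T$ such that a point of degree at most $d$ whose $h$-orbit meets $T$ is mapped into $T$ by $h^{n_T}$.
\end{itemize}
Let $Y$ be irreducible, and let $W$ be a component of $\bigcap_n\overline{\bigcup_{j\ge n}g^jY}$. Then there are $a\ge0$ and $b\ge1$ such that the uniform measures on $\{g^{a+bj}:n\le j<2n\}$ spread $Y$ over $W$.
\end{lem}

\begin{proof}
The intersection is attained at a finite stage, and $g$ permutes its generic points. So there are $a$ and $b$ such that $h=g^b$ maps $W$ dominantly to itself and $W=\overline{\bigcup_jh^jg^aY}$.

We claim that for every closed $Z\subsetneq W$ and every $\epsilon>0$ there is an $h$-stable closed $T\subsetneq W$ with the following property: among $n$ consecutive points of an orbit in $W$ which avoids $T$, at most $\epsilon n+O(1)$ lie in $Z$, uniformly in the orbit.

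We use Noetherian induction, and may take $Z$ irreducible. If $h^iZ\subset Z$ for some $i\ge1$, take $T=\bigcup_{j<i}\overline{h^jZ}$. This is a proper subset because $h$ is dominant. Otherwise, choose $i_0>2/\epsilon$ and put
$$Z'=\bigcup_{1\le i\le i_0}Z\cap h^{-i}Z\subsetneq Z.$$
Visits to $Z\setminus Z'$ are more than $i_0$ steps apart, and the induction hypothesis applies to $Z'$ and $\epsilon/2$. This proves the claim.

Apply it to $Z=W\setminus O$. The open set $O'=\{y\in Y:h^{n_T}g^ay\notin T\}$ is non-empty, since every tail of the $h$-orbit of $g^aY$ is dense in $W$. For $y\in O'$ of degree at most $d$, the $h$-orbit of $g^ay$ avoids $T$ by $(*)$.
\end{proof}

Automorphisms satisfy $(*)$, since for them $hT\subset T$ implies $hT=T$. Our next aim is to establish $(*)$ along standard words.

\subsection*{Split states}
Fix a face $\sigma$ of a chamber $\Delta$, with affine span $\Theta$. The \emph{clusters} are the classes in each $I_a$ for the relation ``$w_i-w_j\in\Z$ on $\sigma$''. We index blocks by the families $\chi=(\chi_a)$ consisting of one cluster $\chi_a\subset I_a$ for each $a$.

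Consider the pairs $(\Delta',\Theta')$ with $\Theta'=\kappa_u^{-1}\Theta$, where $u$ is a word from $\Delta$ to $\Delta'$ such that $\Delta_u\cap\sigma\ne\emptyset$. There are finitely many such pairs, because $\Theta'$ is an intersection of our hyperplanes and meets $\Delta'$.

Let $\Delta'^+$ be the set of $w$ such that, for any two labels $i\neq j$ in one cluster, $w_i-w_j$ lies in the same interval $[m,m+1]$ as it does on $\Delta'$. This set contains $\Delta'$ and $\Theta'$.

\begin{defn}
A \emph{split state} on $(\Delta',\Theta')$ is a state $P$ on $\Delta'$, with a decomposition $V=\bigoplus V_\chi$ and a full flag of each $V_\chi$, satisfying the following two conditions.
\begin{itemize}
\item[(a)] There is an atlas in which each basis vector $e$ lies in the sum of those $V_\chi$ with $i_a(e)\in\chi_a$ for all $D_a$ meeting the chart. Transition coefficients then vanish between different clusters, so $P(w)$ and $\varphi_i(P,w)$ are defined for all $w\in\Delta'^+$.
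\item[(b)] For $w\in\Theta'$, all $\varphi_i(P,w)$ vanish, and the decomposition and flags exhibit $P(w)$ as standard.
\end{itemize}
\end{defn}

Split states form a stack $\fN(\Delta',\Theta')$. It is of finite type over $\fM$, because the additional data are idempotent endomorphisms and flags with bounded numerical invariants.

A map \eqref{kappa} which sends $\Theta''$ to $\Theta'$ and $\Delta''^+$ into $\Delta'^+$ defines a morphism $\fN(\Delta',\Theta')\to\fN(\Delta'',\Theta'')$, by the same formula as for words. The second condition only says that, within each cluster, $w_i-w_j$ deviates from its value on $\Theta''$, respectively $\Theta'$, in the same direction. So if one map sending $\Theta''$ to $\Theta'$ satisfies it, they all do. In particular, every map \eqref{kappa} which preserves $\Theta'$ acts on $\fN(\Delta',\Theta')$. Translations act by automorphisms.

\begin{lem}\label{split}
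Over an algebraically closed field, every state $P$ with $\sigma\subset\Sigma(P)$ underlies a split state on $(\Delta,\Theta)$.
\end{lem}

\begin{proof}
Take $w\in\sigma$, and use the blocks of $P(w)$, grouped by weights. A cluster in $I_a$ determines a graded piece $B$ of $P(w)$ on $D_a$. It is the sum of the restrictions of the blocks with this cluster. With the degree normalized as in $\varphi_i$, it is semistable of degree $0$.

The state $P$ is determined by $P(w)$ together with filtrations of these bundles $B$, whose graded pieces are the $\gr_i$. Since $\varphi_i(P,w)=0$, the steps of the filtrations are subobjects of degree $0$.

Suppose $D_b$ meets $D_a$. Summands of $B$ with different clusters at $D_b$ have no common Jordan--H\"older factor. So every step of the filtration decomposes according to these clusters. Hence, near any point of $\bX$, the decomposition of $V$ according to the clusters at the components through that point is a decomposition of the state. Choosing charts for the summands gives (a). Condition (b) holds on $\sigma$, and it extends to $\Theta$ because $c_1$ and the $\varphi_i$ are affine in $w$.
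\end{proof}

Put $\fN=\fN(\Delta',\Theta')$, and let $g$ be the endomorphism given by a map \eqref{kappa} of length $b\ge1$ which preserves $\Theta'$.

The \emph{ratios} of a split state are the line bundles $\alpha=L\otimes L'^{-1}\in\Pic^\tau$, where $L$ and $L'$ are graded pieces of one block. The map $g$ multiplies them by $p^b$. We call $\alpha$ \emph{$c$-good} if $F^{c*}$ and $F^{(c+1)*}$ have the same kernel on $H^1(\alpha)$. This is a constructible condition.

\begin{lem}\label{witness}
For every $c\ge1$ there is a $c'$ with the following property. Let $x\in\fN_S(\F_Q)$ lie over $s$. Suppose that $p^c$ kills the $p$-primary part of $\Pic^\tau_s(\F_Q)$, and that $p^n\alpha$ is $c$-good for all ratios $\alpha$ of $x$ and all $n\ge c$. Then $g^{c'}x$ is periodic.
\end{lem}

\begin{proof}
Let $w\in\Theta'$ be the fixed point of $\kappa_g$. Its denominators are prime to $p$, and $(gx)(w)=F^{b*}x(w)$. Replace $x$ by $g^cx$. The graded pieces of $x(w)$ now have order prime to $p$, and all $p^n\alpha$ with $n\ge0$ are $c$-good.

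We work over $\bar\F_p$. Say that a bundle $B$ \emph{has delay $e$} if:
\begin{itemize}
\item the pullback $H^0(F^{n*}B)\to H^0(F^{(n+1)*}B)$ is bijective for $n\ge e$;
\item for every $n$, a class in $H^1(F^{n*}B)$ killed by some power of $F^*$ is killed by $F^{e*}$.
\end{itemize}
The ratios have delay $c$.

If $0\to B'\to B\to B''\to0$ is exact and $B',B''$ have delay $e$, then $B$ has delay $2e$. Indeed, the image in $B''$ of a section of a high pullback of $B$ comes from level $e$. Its boundary class dies by level $2e$, so it lifts there. The remaining section of $B'$ comes from level $e$. This gives the first property. For the second, a class which eventually dies comes, after $e$ steps, from a class on $B'$. That class eventually becomes the boundary of a section of $B''$, and this section already exists at the present level. The difference dies in $e$ further steps.

Since $\fN_S(\F_Q)$ has finitely many isomorphism classes, $g^nx\cong g^{n+N}x$ for some $N\ge1$ and all large $n$. We may choose $N$ so that $F^{bN*}$ fixes the graded pieces of $x(w)$. For each block $B_\chi$ of $x(w)$, the bundle $\mathcal Hom(B_\chi,F^{bN*}B_\chi)$ is then a successive extension of ratios. So it has delay $e=2^{r^2}c$, and our isomorphism descends to the blocks of $g^ex$ and $g^{e+N}x$.

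The descended isomorphism respects the flags. It also respects the valuations at some interior point of $\Delta'^+$, since both properties can be checked after Frobenius pullback. By (a), it is an isomorphism of split states.
\end{proof}

\begin{prop}\label{entry}
The endomorphism $g$ of $\fN$ satisfies $(*)$.
\end{prop}

\begin{proof}
Fix $d$ and $T$. Fix also an affine atlas of $\fN$, and enlarge $d$ so that the points under consideration lift to it with degree at most $d$.

\emph{Step 1: the constants.}
There is a bound $d_1$ for the degree of a finite separable extension of $k_0$ contained in an extension of $K_0$ of degree at most $d$. We may assume that $\Pic^0$ is an abelian scheme of constant $p$-rank over $S$, of bounded index in the fibers of $\Pic^\tau$.

Let $\phi\in\pi_1(S)$ be the Frobenius of a closed point. The element $\phi^{d_1!}$ lies in every subgroup of index at most $d_1$. For some $c_0$, it fixes no geometric point of $\Pic^0$ of order $p^{c_0+1}$.

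Let $h$ be the maximum of $h^1(\alpha)$ on $\Pic^\tau$, and put $b_1=a_0\cdot\#\ker(\psi|_A)$. Choose $c$ at least as large as $(h+1)b_1$ and as the constant of Proposition~\ref{ss}. We also require $p^{c-c_0}$ to kill the $p$-primary parts of the groups $\Pic^\tau_s/\Pic^0_s$. Let $c'$ be given by Lemma~\ref{witness}.

\emph{Step 2: a limit point.}
Suppose $(*)$ fails. Then there are points $y_n$ and integers $j_n\to\infty$ with
$$x_n=g^{j_n}y_n\in B:=g^{-(c'+1)}T\setminus g^{-c'}T.$$
Here $y_n$, and a lift of $x_n$ to the atlas, are defined over a field $K_n$ with $[K_n:K_0]\le d$.

Let $K^*$ be a non-principal ultraproduct of the $K_n$. The lifts define a $K^*$-point $x^*$ of the atlas, lying over $B$. Let $\mathcal V$ be a smooth dense open subset of its closure in the atlas over $S$, small enough to lie over the model $B_S$. The image of $\pi_1(\mathcal V)$ in $\pi_1(S)$ has index at most $d_1$.

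Let $\alpha$ be a ratio. Then $\psi\alpha(x_n)$ is divisible by $p^{bj_n}$ in $A_0(K_n)$. Multiplication by $p^{a_0}$ is the $q$-Frobenius of $A_0$. So the coordinates of $\psi\alpha(x^*)$ lie in the perfect field $\bigcap_e(K^*)^{p^e}$.

This field is algebraically independent from $k_0$ over $\F_q$. Indeed, characteristic polynomials show that it is algebraic over the analogous subfield of the ultrapower of $K_0$. The derivations dual to a separating transcendence basis of $K_0$ extend to the ultrapower and vanish on this perfect subfield. So the basis remains algebraically independent over it.

\emph{Step 3: good ratios.}
Put $\beta=p^c\alpha$. If $\beta(x^*)\notin A$, shrink $\mathcal V$ so that $\beta\notin A$ everywhere.

Suppose that $\beta(x^*)\in A$. Let $J\subset A_0$ be the closure of $\psi\beta(x^*)$ over $\F_q$. By Step~2, the map $\mathcal V\to J\times_{\F_q}S$ is dominant. We may assume that its fibers are equidimensional.

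Let $\beta'$ be any point of $A$ over the generic point of $J_{k_0}$. Since $p^{a_0}J=J$, the multiples $p^n\beta'$ define at most $b_1$ points of the $k_0$-scheme $A$. The rank of $F^{j*}$ on $H^1$ depends only on this scheme point. At a periodic point, once the kernels for two consecutive multiples of the period agree, all later kernels agree. So the kernels are constant after $h$ periods. It follows that all $p^n\beta'$ are $c$-good.

By constructibility, there is a dense open set $O\subset J\times S$ such that $p^i\beta'$ is $c$-good whenever $\beta'\in A_S$, $\psi\beta'\in O$ and $0\le i<a_0$.

\emph{Step 4: counting.}
Let $Q=q^m$ and $e=\dim\mathcal V$. For each $j$, the number of $x\in\mathcal V(\F_Q)$ with
$$\big({\rm Frob}_q^j\,\psi\beta(x),\ s(x)\big)\notin O$$
is $O(Q^{e-1})$. This bound is uniform in $j$, because ${\rm Frob}_q$ permutes $J(\F_Q)$. Only $j$ modulo $m$ matters. So these conditions, for all $j$ and all ratios, exclude $O(mQ^{e-1})$ points.

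By the Chebotarev theorem, there is an $\epsilon>0$ such that, for infinitely many $m$, at least $\epsilon Q^e$ points of $\mathcal V(\F_Q)$ have a Frobenius which acts on the $p^{c_0+1}$-torsion points of $\Pic^0$ as a conjugate of $\phi^{d_1!}$. Choose such a point $x$ which is not excluded.

Then $p^c$ kills the $p$-primary part of $\Pic^\tau_s(\F_Q)$. If $\beta(x)\in A$, all $p^n\beta(x)$ are $c$-good by Step~3. If $\beta(x)\notin A$, then no $p^n\beta(x)$ lies in $A$, since $\beta(x)$ has order prime to $p$. These multiples are then $c$-good by Proposition~\ref{ss}.

By Lemma~\ref{witness}, $g^{c'}x$ is periodic. But it lies outside the $g$-stable set $T_S$, and its image lies inside. This is a contradiction.
\end{proof}

\subsection*{Proof of Theorem~\ref{finite}}
Call a pair $(y,u)$ a \emph{break} if $u$ has positive length, $uy\in\fM$, and $u$ is non-standard at every point of a neighborhood of $y$. A word which contains a break as a subword is itself a break.

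Suppose the theorem is false. By Lemma~\ref{closure} and Lemma~\ref{sigma}~(2), any $c_*+1$ consecutive words $u_j$ as in the statement form a break. So there are orbits in $\fM$ with arbitrarily many disjoint breaks.

Let $Z_m\subset\fM$ be the closure of the set of endpoints of orbits with at least $m$ disjoint breaks. For large $m$, the set $Z_m$ is a fixed non-empty closed set $Z$. If $y\in Z$ and $uy\in\fM$, then $uy\in Z$. We choose $K_0$ so that all generic points of $Z$ have representatives over it.

\begin{claim}\label{pred}
For each component $W'$ of $Z$ there are a component $W$, with generic point $\eta$, and measures $\nu_n$ which spread $W$ over $W'$ and are supported on words of positive length that are non-standard at $\eta$.
\end{claim}

\begin{proof}
\emph{Step 1: minimal breaks.}
Since $Z_{m+1}=Z_m$, the points $x=uy$, with $y\in Z$ and $(y,u)$ a break, are dense in $Z$. For each such $x$, choose a break $(y,u)$ of minimal length with $y\in Z$ and $x\in\overline{\{uy\}}$. Being a break is an open condition, so we may take $y$ to be a generic point of $Z$.

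We thus find a generic point $\eta$ of $Z$, and a set of such minimal words $u$, for which the points $u\eta$ are dense in $W'$. If some $u\eta$ is the generic point of $W'$, this word proves the claim. Otherwise we may discard finitely many words. We may also pass to a suitable member of any finite partition of the set of words.

Write $u=v\gamma e$, where $e$ has length $1$ and $v$ has length $c_*$. We have $e\eta\in Z$ by \eqref{back}. By minimality, $(e\eta,v\gamma)$ is not a break. By Lemma~\ref{closure}, $\gamma$ is standard at $e\eta$.

We may assume that $e$ and $v$ are fixed, and that all $\Delta_\gamma$ meet one face $\sigma\subset\Sigma(e\eta)$. Let $\Delta$ be the chamber of $e\eta$, and let $\Theta$ be the affine span of $\sigma$. We may also assume that all $\gamma$ end at the same pair $(\Delta',\Theta')$. By Lemma~\ref{split}, $e\eta$ lifts to a split state $x_0$. Put $\fN=\fN(\Delta',\Theta')$.

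\emph{Step 2: a normal form.}
Let $\Gamma$ be the lattice of integral translations of $\Theta'$. It acts on $\fN$ by automorphisms $t_\delta$.

Two of the words $\gamma$, of different lengths, give a map $\kappa_g=\kappa_\gamma^{-1}\kappa_{\gamma'}$ of length $b\ge1$ which preserves $\Theta'$. Let $g$ be the corresponding endomorphism of $\fN$, and let $w_g\in\Theta'$ be the fixed point of $\kappa_g$. We may assume that the lengths of all $\gamma$ are congruent modulo $b$.

Compose a long $\kappa_\gamma$ with a suitable translation in $\Gamma$. This gives a map $\kappa_1$ with $\kappa_1\Theta'=\Theta$ and $\kappa_1w_g\in\sigma$. Let $\gamma_1$ be the corresponding morphism of split states. Comparing affine maps shows that all but finitely many $\gamma$ have the form
$$t_\delta\,g^j\gamma_1,\qquad\delta\in\Gamma,\quad j\ge0.$$

Let $Y$ be the closure of $\gamma_1x_0$. Let $R$ be the closure of the $\Gamma$-orbit of $\bigcap_n\overline{\bigcup_{j\ge n}g^jY}$. It contains $\gamma x_0$ for all but finitely many $\gamma$. So $R$ has a component $R'$ with the following property: after forgetting the splitting, $v$ sends its generic point to a point $\zeta\in\fM$ whose closure contains $W'$.

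\emph{Step 3: spreading.}
By Proposition~\ref{entry}, applied to the powers of $g$, Lemma~\ref{cyclic} holds for $g$. Apply it to $g$, and then successively to the $t_\delta$ for $\delta$ in a basis of $\Gamma$. For an automorphism, the limit set in that lemma is the closure of the full orbit. We obtain measures which spread $Y$ over $R'$. The $n$-th one is supported on maps $t_\delta g^j$ with $j\ge n$ and $\|\delta\|=O(n)$.

Spread $(\eta,x_0)$ out over an irreducible variety. This variety dominates both $W=\overline{\{\eta\}}$ and $Y$. By Noether normalization in families, there is a $d_0$ such that, in each fiber over a point of $W$ with values in an infinite field, the points of relative degree at most $d_0$ are dense. So, given a non-empty open subset of $Y$, every sufficiently general $y\in W$ of degree at most $d$ has a lift of degree at most $dd_0$ mapping into it.

Hence the maps $v\,t_\delta g^j\gamma_1\,e$ spread $W$ over $\overline{\{\zeta\}}$, provided that they are words.

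\emph{Step 4: these maps are non-standard words.}
Let $\kappa'(z)=\kappa_1\kappa_g^j(z+\delta)$. As $n\to\infty$, the set $\kappa'(\Delta')$ converges to $\kappa_1w_g\in\sigma$. Fix one of the original words $\gamma$, and let $z\in\Delta'$.

With respect to a hyperplane containing $\sigma$, the points $\kappa'(z)$ and $\kappa_\gamma(z)$ have the same sign, since both maps send $\Theta'$ to $\Theta$. With respect to any other hyperplane, $\kappa'(z)$ lies strictly on the side of $\sigma$ for large $n$. Therefore $\kappa'(z)\in\Delta$, and $\kappa_\gamma(z)$ lies in the closure of the face of $\kappa'(z)$.

The first fact says that $\kappa'$ is a word. The second persists after applying $\kappa_e$. Now $\Sigma(\eta)$ is a union of closed faces, and $v\gamma e$ is not standard at $\eta$. So the new words are not standard at $\eta$ either.

Finally, every non-empty open subset of $\overline{\{\zeta\}}$ contains the image of $\eta$ under some word. So $\zeta\in Z$, and $\overline{\{\zeta\}}=W'$.
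\end{proof}

The set $Z$ has finitely many components. Composing the measures of Claim~\ref{pred} along a cycle, we find a component $W$, with generic point $\eta$, and measures $\nu_n$ which spread $W$ over itself and are supported on words non-standard at $\eta$. Let $O\subset W$ be a dense open set on which $\Sigma$ is constant.

Draw $2^{\dim W+1}$ words independently according to $\nu_n$, where $\dim$ is the dimension of the topological space. Any given non-empty product of distinct draws sends $\eta$ into $O$ with probability tending to $1$. So we can choose the draws such that all these products, in all orders, send $\eta$ into $O$.

For a non-empty set $\mathcal U$ of draws, let $\rho(\mathcal U)$ be the minimum of $\dim\overline{\{u\eta\}}$ over the non-empty products $u$ of distinct members of $\mathcal U$. Cut the set of all draws into two halves. If one half has a larger value of $\rho$, pass to it and repeat. This happens at most $\dim W$ times. So we find disjoint sets $\mathcal U,\mathcal U'$ with
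$$\rho(\mathcal U)=\rho(\mathcal U')=\rho(\mathcal U\cup\mathcal U').$$

Let $u$ and $u'$ realize the first two minima. The point $uu'\eta$ is a specialization of $u\eta$, and its closure has at least the same dimension. Thus $uu'\eta=u\eta$. Similarly $u'u\eta=u'\eta$. For $\xi=u\eta\in O$ we obtain
$$uu'\xi=u(u'u\eta)=uu'\eta=\xi.$$

The word $uu'$ is not standard at $\xi$, because $\Sigma(\xi)=\Sigma(\eta)$. By Lemma~\ref{periodic} and Lemma~\ref{sigma}~(2), there is a $uu'$-periodic point of $\fM_S(\bar\F_p)$ at which $uu'$ is not standard. No power of $uu'$ is standard there either. This contradicts Lemma~\ref{sigma}~(4), and proves Theorem~\ref{finite}, hence Theorem~\ref{key}. \qed

\section{The main theorem}

\begin{thm}\label{main}
Let $X$ be a smooth connected quasi-projective variety over an algebraically closed field of characteristic $p>0$, with tame fundamental group $\pt$.
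\begin{itemize}
\item[(i)] All regular singular stratified bundles on $X$ are trivial if and only if $\pt=1$.
\item[(ii)] All irreducible regular singular stratified bundles on $X$ have rank $1$ if and only if $[\pt,\pt]$ is a pro-$p$-group.
\item[(iii)] All regular singular stratified bundles on $X$ are direct sums of rank $1$ objects if and only if $\pt$ is abelian of order prime to $p$.
\end{itemize}
\end{thm}

\begin{proof}
For the ``only if'' parts, apply Theorem~\ref{facts}~(2) to the regular representations of the finite quotients of $\pt$, as in \cite[Theorem~1.10]{Gi}. These representations are trivial, triangularizable and diagonalizable respectively. We prove the converses.

\emph{Surfaces.} A smooth surface has a good compactification.

For (ii), let $E$ be irreducible, and let $Y\to X$ be the covering of Proposition~\ref{unram}. By Theorem~\ref{key} on $Y$, the bundle $E|_Y$ has a subobject of rank $1$. By Lemma~\ref{rankone}, there is a rank $1$ object $L$ on $X$ such that $(E\otimes L^{-1})|_Y$ has a rank $1$ subobject of finite order. The Galois conjugates of this subobject span $(E\otimes L^{-1})|_Y$, since their sum descends to $X$.

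So $E\otimes L^{-1}$ is trivialized by a tame covering, and it comes from an irreducible representation of a finite quotient of $\pt$. The commutator subgroup of this quotient is a $p$-group. Hence the representation has dimension $1$ \cite[Lemma~2.5]{ES}.

For (iii), all the groups $H^1(\pt,\chi)$ vanish, so Theorem~\ref{key} applies on $X$ itself. Let $E$ be indecomposable, with rank $1$ subobject $L$. The exponents of $E\otimes L^{-1}$ are integers, so it extends to a stratified bundle on $\bX$. The group $\pi_1(\bX)$ is a quotient of $\pt$. By \cite[Theorem~3.9~(iii)]{ES}, the extension is a sum of rank $1$ objects. So $E$ has rank $1$.

Statement (i) follows from (iii) and Lemma~\ref{rankone}.

\emph{Other dimensions.} If $X$ is a curve, apply the surface case to $X\times\PP^1$.

If $\dim X\ge3$, take $C$ and $X'$ as in Proposition~\ref{lef}. Each of the three group-theoretic conditions passes to $\pt(X')$. So $E|_{X'}$, and hence $E|_{C_K}$, is respectively trivial, a successive extension of rank $1$ objects, or a sum of such objects.

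The same holds for $E|_C$. Indeed, ${\rm Hom}$ commutes with the extension $K/k$, and an irreducible object stays irreducible because its endomorphism ring is $k$.

Proposition~\ref{lef}~(2) extends the rank $1$ subobjects from $C$ to $X$, which gives (ii) and (iii). For (i), apply it to the graphs of horizontal sections in $(\sO_X\oplus E)|_C$.
\end{proof}

\begin{rmk}
By Fulton's theorem \cite{Fu}, the complement of a nodal curve in $\PP^2$ has an abelian tame fundamental group. Its order is prime to $p$ because $\PP^2$ is simply connected. So every regular singular stratified bundle on such a complement is a sum of rank $1$ objects.

Over $\mathbb C$, semi-simplicity already fails on $\mathbb G_m$, because of the logarithm. In characteristic $p$ there is no such obstruction, since the logarithmic differential operators act semi-simply along the boundary.
\end{rmk}

\begin{rmk}
For projective $X$, an irreducible stratified bundle of rank $r$ yields an irreducible representation of $\pi_1$ of the same dimension \cite[Theorem~2.3]{ES}. We do not prove this rank by rank statement for open varieties. Our argument needs the bounded entry times of Proposition~\ref{entry}, and we have them only under condition (C). Nor do we settle whether a morphism inducing an isomorphism on $\pt$ induces an equivalence on regular singular stratified bundles \cite[Question~3.1~i)]{Es}.
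\end{rmk}

\end{document}
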